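# Soliton resolution for the sharp-line Maxwell–Bloch equations with arbitrary finite-energy pulses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove soliton resolution inside the light cone for the sharp-line Maxwell–Bloch equations, with no genericity assumption on the spectrum. The incident pulse is any square-integrable function. The medium may start stable, unstable, or in any state with square-integrable gradient. For each initial state at most one pulse leaves the medium inverted. For every other pulse the solution approaches a sum of degenerate soliton groups on the stable background. These groups are generated by the zeros of one bounded analytic function. The function may have multiple zeros, infinitely many zeros, zeros of equal modulus, real zeros and a singular inner factor. We give the trajectories and norming constants of all groups explicitly, together with the limiting distribution of the field energy. As a special case, we locate every peak of an $N$th-order soliton.

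## 1 Introduction

The subject of this paper is the long-time behaviour of the sharp-line Maxwell–Bloch equations (MBEs)

$$q_z=-P,\qquad P_t=-2qD,\qquad D_t=2\operatorname{Re}(\bar qP),\qquad D^2+|P|^2=1, \tag{1}$$

in the light cone $t,z\ge0$. Here $q$ is the optical field, $P$ the polarization and $D$ the population inversion. The system is the compatibility condition of the Lax pair [2, 3]

$$\Phi_t=(i\lambda\sigma_3+Q)\Phi,\quad \Phi_z=-\frac{i}{2\lambda}\rho\,\Phi,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\quad \rho=\begin{pmatrix}D&P\\ \bar P&-D\end{pmatrix}. \tag{2}$$

The data are the incident pulse $q_0(t)=q(t,0)$ and the initial state $\rho_0(z)=\rho(0,z)$. The stable medium has $\rho_0=-\sigma_3$, and the unstable medium (the amplifier) has $\rho_0=\sigma_3$.

Li [1] proved that a reflectionless solution with finitely many simple eigenvalues separates into *degenerate soliton groups* (DSGs), which are bound states of solitons with a common velocity. That paper leaves open the peak positions and the displacement of a high-order soliton. It also asks how solitons and radiation interact in an unstable medium.

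Solutions with radiation have been studied under spectral assumptions. Li and Miller [4] treat the region $z/t\to0$ for Schwartz pulses without eigenvalues or spectral singularities. The closest result to ours is due to Kotlyarov and Minakov [5, Theorem 1.2]. They discovered that the solitons of an amplifier come from the zeros of the reflection coefficient. They assume that the pulse has compact support and that the scattering coefficient $b$ is $O(\lambda^{-2})$. They also assume that the zeros of $b$ are simple, nonreal and of distinct moduli, which excludes DSGs with more than one soliton.

For the nonlinear Schrödinger and Hirota equations, reflectionless DSGs are analyzed in [7], and the logarithmic splitting of multiple poles in [8, 9, 10]. Spectral anomalies cannot be removed by assuming smoothness and decay, since they occur for Schwartz potentials [11].

We extend the soliton asymptotics of [1], and the leading-order asymptotics of [5, Theorem 1.2], to all $q_0\in L^2$ and all $\rho_0$ with $\rho_0'\in L^2$. We do not use steepest descent. The Jost solutions form a normal family, and we identify all of its limit points.

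Several ingredients come from earlier work. Jost solutions attached to the two edges of the quadrant appear in [5, 6]. The Hardy-space view of scattering is that of nonlinear Fourier analysis [12, 13]. The principle that limit points are reflectionless is modelled on Remling's theorem [14]. The exchange of $t$ and $z$ is the familiar symmetry of Pohlmeyer's reduction [15]. Our use of a $\lambda$-dependent local conservation law is in the spirit of [16].

## 2 Main results

### 2.1 Assumptions and notations

Throughout, $\rho_0$ is locally absolutely continuous and

$$q_0\in L^2(0,\infty),\qquad \rho_0'\in L^2(0,\infty). \tag{3}$$

A solution has continuous $\rho$ and satisfies (1) in integrated form. It exists and is unique (Section 3.1). Let $\Phi$ solve (2) with $\Phi(\lambda;0,0)=I$. We write

$$y=\operatorname{Im}\lambda,\qquad \theta=\lambda t+\frac{z}{2\lambda},\qquad b_\mu(\lambda)=\frac{\lambda-\mu}{\lambda-\bar\mu}.$$

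Choose $g_0(0)\in SU(2)$ with $\rho_0(0)=g_0(0)\sigma_3g_0(0)^{-1}$, and solve $g_0'=\frac12\rho_0'\rho_0g_0$. Then $\rho_0=g_0\sigma_3g_0^{-1}$, and $g_0^{-1}g_0'$ is off-diagonal and square integrable.

$H^\infty$ denotes the bounded analytic functions on the upper half plane $\mathbb C_+$. We use their canonical factorization and Smirnov's maximum principle [17, Chapter II]. The latter says that if $f,g\in H^\infty$, the inner part of $g$ divides $f$, and $|f|\le|g|$ a.e. on $\mathbb R$, then $|f|\le|g|$ in $\mathbb C_+$. An inner function divides a vector if it divides both components.

### 2.2 Spectra and the final state of the medium

**Lemma 1 (Jost solutions).** *There are unique analytic functions $u_0,v_0:\mathbb C_+\to\mathbb C^2$ such that*

$$u=e^{-i\theta}\Phi u_0,\qquad v=e^{i\theta}\Phi v_0 \tag{4}$$

*satisfy $u(\lambda;t,0)\to e_1$ as $t\to\infty$ and $g_0(z)^{-1}v(\lambda;0,z)\to e_1$ as $z\to\infty$. For all $t,z\ge0$ we have $|u|,|v|\le1$ in $\mathbb C_+$, with equality a.e. on $\mathbb R$. Neither $u_0$ nor $v_0$ has a nonconstant inner divisor.*

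The spectrum is encoded by

$$W(\lambda)=\det(u_0,v_0)=\det(u,v). \tag{5}$$

For the stable medium we may take $v_0=e_2$, so $W=u_{0,1}$ is the reciprocal of the transmission coefficient. For the unstable medium we may take $v_0=e_1$, so $W=-u_{0,2}$ is, up to conventions, the function $b$ of [5].

**Theorem 1 (Dichotomy).** *There is a constant $C$ such that the following hold for all $T,Z>0$.*

1. *If $W\not\equiv0$, then $\int_0^T\!\int_0^Z(1+D)\,dz\,dt\le C(T+Z)$.*
2. *If $W\equiv0$, then $\int_0^T\!\int_0^Z(1-D)\,dz\,dt\le C(T+Z)$.*

*For each $\rho_0$ there is at most one pulse $q_0$ with $W\equiv0$.*

For the unstable medium the exceptional pulse is $q_0=0$. Any other constant state has no exceptional pulse, because $W(i\infty)\ne0$.

The superluminal solitons of [1] have $D\to1$ along every ray of the quadrant, so they are exceptional. Hence any change of their incident pulse in $L^2(0,\infty)$, with $\rho_0$ fixed, makes the medium relax.

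From now on $W\not\equiv0$. Let $\mu$ run over its distinct zeros in $\mathbb C_+$, with multiplicities $m_\mu$. Define $c_\mu\neq0$ by $u_0(\mu)=c_\mu v_0(\mu)$. The canonical factorization gives

$$\ln|W(\lambda)|=\sum_\mu m_\mu\ln|b_\mu(\lambda)|-\frac1\pi\int_{\mathbb R}\frac{y\,d\nu(x)}{|x-\lambda|^2}-\alpha_\infty y,\qquad d\nu=\ln\frac1{|W(x)|}\,dx+d\nu_s, \tag{6}$$

where $\alpha_\infty\ge0$ and $\nu_s\geq0$ is singular. Both $\nu([-R,R])$ and $\sum_{|\mu|\le R}m_\mu\operatorname{Im}\mu$ are finite for every $R$.

### 2.3 Degenerate soliton groups

We need DSGs that may contain infinitely many solitons.

**Lemma 2.** *Let $\Lambda\subset\{|\lambda|=r\}\cap\mathbb C_+$ satisfy $S=\sum_{\mu\in\Lambda}\operatorname{Im}\mu<\infty$, and put $B=\prod_{\mu\in\Lambda}b_\mu$. Given complex lines $\ell_\mu\subset\mathbb C^2$, there is a matrix function $\Theta\in H^\infty$, analytic at $0$ and $\infty$, with $\Theta(\infty)=I$ and*

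$$\Theta\text{ unitary a.e. on }\mathbb R,\qquad \det\Theta=B,\qquad \Theta(\mu)\ell_\mu=0\quad(\mu\in\Lambda). \tag{7}$$

*Every $H^\infty$ solution of (7) is $E\Theta$ with a constant $E\in SU(2)$. The quantities*

$$q[\Theta]=-2i\lim_{\lambda\to\infty}\lambda\Theta_{12},\qquad \rho[\Theta]=-\Theta(0)\sigma_3\Theta(0)^{-1}$$

*satisfy $|q[\Theta]|\le2S$ and $\|\rho[\Theta]+\sigma_3\|\le4S/r$. They and $\Theta(\lambda)$ depend continuously on the lines, in the product topology. If every line is a coordinate axis, then $q[\Theta]=0$ and $\rho[\Theta]=-\sigma_3$.*

The **DSG with eigenvalues $\Lambda$ and norming constants $\omega_\mu$** is the pair $(q[\Theta],\rho[\Theta])$ for the lines

$$\ell_\mu=\mathbb C\,\big(1,\,-\omega_\mu B'(\mu)e^{-2i\theta(\mu;t,z)}\big)^{\top}. \tag{8}$$

If $\Lambda$ is finite, $\Theta\operatorname{diag}(B^{-1},1)$ solves Riemann–Hilbert Problem 1 of [1] with $D_-=-1$. So this is the DSG of [1].

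### 2.4 Soliton asymptotics

**Definition.** A zero $\mu$ carries $m_\mu$ *labels* $a=(\mu,k)$, where $0\le k<m_\mu$. Put $l=m_\mu-1-k$. The *trajectory* of $a$ is

$$T_a(z)=\frac{z}{2|\mu|^2}+\frac{l-k}{2\operatorname{Im}\mu}\ln z. \tag{9}$$

A *group* $G$ is a maximal set of labels with a common trajectory $T_G$. Its zeros are distinct and have a common modulus $r_G$. A label $a$ *trails* $G$ if $T_a(z)-T_G(z)\to+\infty$. Set

$$\Delta_G(\lambda)=\prod_{(\mu,k)\text{ in or trailing }G}b_\mu(\lambda)\;\cdot\;\exp\left(\frac i\pi\int_{[-r_G,r_G]}\frac{\chi(x)\,d\nu(x)}{x-\lambda}\right), \tag{10}$$

where $\chi=1$ on $(-r_G,r_G)$ and $\chi(\pm r_G)=\frac12$. For $a=(\mu,k)\in G$ set

$$\omega_a(z)=(-1)^l\,\frac{l!}{k!}\,c_\mu\left(\frac{2z\operatorname{Im}\mu}{|\mu|^2\mu}\right)^{k-l}\lim_{\lambda\to\mu}\frac{(\lambda-\mu)^{k-l+1}W(\lambda)}{\Delta_G(\lambda)^2}. \tag{11}$$

Let $(q_G,\rho_G)(t,z)$ be the value at $(t,z)$ of the DSG whose eigenvalues are the zeros in $G$ and whose norming constants are $\omega_a(z)$.

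The limit in (11) is finite and nonzero, because $\Delta_G$ vanishes to order $k+1$ at $\mu$. Moreover,

$$|\omega_a(z)e^{-2i\theta(\mu)}|=\text{const}\cdot e^{2\operatorname{Im}\mu\,(t-T_G(z))}.$$

Lemma 2 therefore shows that each group is localized:

$$(q_G,\rho_G)\to(0,-\sigma_3)\quad\text{uniformly as }|t-T_G(z)|\to\infty. \tag{12}$$

**Theorem 2 (Soliton resolution).** *Assume (3) and $W\not\equiv0$, and fix $R>1$. The series below converge absolutely and uniformly, and the following hold as $z\to\infty$.*

1. *The field satisfies*
$$\Big\|q(\cdot,z)-\sum_{r_G\le R}q_G(\cdot,z)\Big\|_{(L^2+L^\infty)(z/(2R^2),\,\infty)}\to0.$$
*If $q_0\in H^1(0,\infty)$, the convergence holds in $L^\infty$.*
2. *Uniformly for $R^{-1}\le\sqrt{z/(2t)}\le R$,*
$$\rho(t,z)=-\sigma_3+\sum_{R^{-1}\le r_G\le R}\big(\rho_G(t,z)+\sigma_3\big)+o(1).$$
3. *If $\rho_0=-\sigma_3$, then $q(\cdot,z)-\sum_Gq_G(\cdot,z)\to0$ in $(L^2+L^\infty)(0,\infty)$, with the sum over all groups.*

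The radiation disappears in these norms, but it still carries energy.

**Theorem 3 (Energy distribution).** *Under the same assumptions, define*

$$\mathcal E(r)=4\sum_{|\mu|<r}m_\mu\operatorname{Im}\mu+\frac2\pi\,\nu(\{0<|x|<r\}).$$

*At every continuity point $r>0$ of $\mathcal E$,*

$$\lim_{z\to\infty}\int_{z/(2r^2)}^\infty|q(t,z)|^2\,dt=\mathcal E(r).$$

**Remark 1.** Elementary pulses already fall outside the assumptions of [5]. For a real pulse in an amplifier, zeros off the imaginary axis come in pairs $\mu,-\bar\mu$ of equal modulus. For $q_0=\mathbf 1_{[0,T]}$,

$$W=-e^{i\lambda T}\,\frac{\sin\big(T\sqrt{\lambda^2+1}\big)}{\sqrt{\lambda^2+1}},$$

which has infinitely many real zeros. Theorem 2 gives one soliton for each positive integer smaller than $T/\pi$.

**Remark 2.** We obtain no rate of convergence. Under their stronger hypotheses, [1] has exponential errors and [5] computes the $t^{-1/2}$ correction. The front $t=o(z)$ cannot be included for general $\rho_0$, since the field of an amplifier can be unbounded there [5, Theorem 1.1].

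### 2.5 High-order solitons

For the $N$-soliton solutions of [1] in a stable medium, (11) reduces to the constants $\omega^{(+)}_{j,k}$ of [1, Theorem 3]. For high-order solitons it gives the peak positions and the displacement.

**Corollary 1.** *Consider the $N$th-order soliton of [1] in a stable medium, with eigenvalue $\lambda_\circ$ and leading norming constant $\omega_{\circ,0}$. Put $r=|\lambda_\circ|$ and $\eta=\operatorname{Im}\lambda_\circ$. As $z\to\infty$ it resolves into $N$ solitons of amplitude $2\eta$, with peaks at*

$$t=\frac z{2r^2}+\frac1{2\eta}\left[(N-1-2k)\ln\frac{4\eta^2z}{r^3}+\ln\frac{k!}{(N-1-k)!}+\ln\frac{(2\eta)^N}{|\omega_{\circ,0}|}\right],\qquad 0\le k<N.$$

*The mean of these positions lies on the line $z=2r^2t+\dfrac{r^2}{\eta}\ln\dfrac{|\omega_{\circ,0}|}{(2\eta)^N}$.*

## 3 Jost solutions and a priori estimates

### 3.1 Existence, duality and proof of Lemma 1

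Given a continuous $P$, put $q=q_0-\int_0^zP$ and solve $\rho_t=[Q,\rho]$ with initial value $\rho_0$. This produces a new $P$. The flow of $\rho$ is a rotation, so inputs $P_1,P_2$ give outputs that differ by at most $2\int_0^t\!\int_0^z|P_1-P_2|$. Picard iteration therefore yields a unique global solution.

To construct $\Phi$, solve the $z$-equation on $t=0$ and then the $t$-equation. The function $\Phi_z+\frac{i}{2\lambda}\rho\Phi$ solves the $t$-equation with zero initial value, so it vanishes. The matrix $\Phi$ is analytic for $\lambda\ne0$, has determinant one and is unitary for real $\lambda$. Taking Hermitian parts in (2) gives

$$\|\Phi\|\le\exp\Big(t|y|+\frac{z|y|}{2|\lambda|^2}\Big). \tag{13}$$

**Duality.** Let $g_t=Qg$ with $g(0,z)=g_0(z)$, so that $\rho=g\sigma_3g^{-1}$. Put $\tilde Q=-g^{-1}g_z$ and $\tilde\rho=g^{-1}\sigma_3g$. From $Q_z=-\frac12[\sigma_3,\rho]$ we get

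$$\tilde Q_t=-\tfrac12[\sigma_3,\tilde\rho],\qquad \tilde\rho_z=[\tilde Q,\tilde\rho],\qquad \tilde D=D.$$

Thus $(\tilde Q,\tilde\rho)$ solves the MBEs with $t$ and $z$ exchanged, and its incident pulse is in $L^2$.

A vector $u$ of the form (4) satisfies

$$\partial_tu_1=qu_2,\qquad \partial_tu_2=-2i\lambda u_2-\bar qu_1,\qquad u_z=-\frac i{2\lambda}(I+\rho)u. \tag{14}$$

The vector $g^{-1}v$ satisfies the same system for the dual solution, with spectral parameter $-1/(2\lambda)\in\mathbb C_+$. So it suffices to prove Lemma 1 for $u$.

**Proof of Lemma 1.** By (14),

$$\partial_t|u|^2=4y|u_2|^2,\qquad \partial_z|u|^2=-\frac y{|\lambda|^2}u^\dagger(I+\rho)u\le0. \tag{15}$$

On $z=0$, solve the $t$-equation backwards from $u(T)=e_1$. For $t\le T$ we get $|u|\le1$ and $\int_0^T|u_2|^2\,dt\le1/(4y)$. Hence

$$|u_1(\lambda;t,0)-1|\le\frac{\|q_0\|_{L^2(t,\infty)}}{2\sqrt y}. \tag{16}$$

By Montel's theorem, the values at $t=0$ converge along some sequence $T\to\infty$ to a function $u_0$. The corresponding solution satisfies $|u|\le1$ and (16), so it tends to $e_1$. The determinant of two solutions is a multiple of $e^{-2i\lambda t}$, so any two bounded solutions are proportional. This gives uniqueness.

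Let $F$ be the product of the greatest inner divisor of $u_0$ and the outer function with boundary modulus $|u_0|$. Then $|u_0|\le|F|\le1$. By (16), $F$ has no factor $e^{ic\lambda}$ with $c>0$.

By (13), the inner part of $F$ divides $e^{2i\lambda t}u(\lambda;t,0)$. It is coprime to $e^{2i\lambda t}$, so it divides $u(\lambda;t,0)$. On $\mathbb R$ we have $|u|=|u_0|=|F|$, and therefore $|u(\lambda;t,0)|\le|F(\lambda)|$ in $\mathbb C_+$. Letting $t\to\infty$ gives $|F|\equiv1$. Finally, (15) extends the bound $|u|\le1$ to $z>0$. ∎

We shall often use the following identity. For a linear functional $L$ of norm one on $\mathbb C^2$,

$$h:=(Lv_0)\,u-e^{-2i\theta}(Lu_0)\,v=We^{-i\theta}\Phi\begin{pmatrix}Le_2\\-Le_1\end{pmatrix},\qquad\text{so that}\quad |h|\le|W|e^{2ty}. \tag{17}$$

### 3.2 Proof of Theorem 1

At $\lambda=iy$ define

$$f=2y\ln|u|,\qquad s=\frac{|u_2|^2}{|u|^2},\qquad p=\frac{2u_1\bar u_2}{|u|^2},\qquad \kappa=\frac{u^\dagger(I+\rho)u}{|u|^2}\in[0,2].$$

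Then (15) reads

$$f_t=4y^2s,\qquad f_z=-\kappa. \tag{18}$$

The unit vectors $(p,1-2s)$ and $(P,D)$ of $\mathbb C\times\mathbb R$ have inner product $\kappa-1$. The first is at distance $2\sqrt s$ from $(0,1)$. The triangle inequality therefore gives

$$1+D\le2\kappa+4s,\qquad 1-D\le2(2-\kappa)+4s. \tag{19}$$

If $W\not\equiv0$, choose $y$ with $W(iy)\ne0$. Since $|W|\le|u|\le1$, the function $f$ is bounded. By (18), the integrals $\int_0^\infty s\,dt$ and $\int_0^\infty\kappa\,dz$ are uniformly bounded. Part 1 follows from (19).

If $W\equiv0$, then (17) gives $(Lv_0)e^{iz/\lambda}u=(Lu_0)e^{-2i\lambda t}v$. The left side is bounded for $|\lambda|\ge1$, and the right side for $|\lambda|\le1$. So this function is in $H^\infty$, and its boundary values show that its norm is at most one. Choosing $L$ with $Lv_0(iy)\neq0$, we find that $f+2z$ is bounded above. It is also nondecreasing in both variables. Hence $\int_0^\infty s\,dt$ and $\int_0^\infty(2-\kappa)\,dz$ are uniformly bounded, and part 2 follows.

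Suppose that two pulses give $W\equiv0$ for the same $\rho_0$, and let $\Phi_1,\Phi_2$ be their fundamental matrices on $z=0$. The vector $w=u_0/u_{0,1}$ is the same for both. For $y\ge y_0$ with $y_0$ large, (13) and (16) show that the columns of $\Phi_j\cdot(w,e_2)$ are $O(e^{-ty})$ and $O(e^{ty})$. These matrices have determinant one. Hence the entire function $E=\Phi_1\Phi_2^{-1}$ is bounded for $y\ge y_0$.

It is bounded for $y\le-y_0$ by the symmetry $\Phi(\lambda)=\sigma_2\overline{\Phi(\bar\lambda)}\sigma_2$, and in the remaining strip by (13). So $E$ does not depend on $\lambda$. The equation $E_t=i\lambda[\sigma_3,E]+Q_1E-EQ_2$ forces $E$ to be diagonal, and its diagonal part gives $E_t=0$. Thus $E=I$ and $Q_1=Q_2$. ∎

### 3.3 Uniform bounds inside the light cone

**Lemma 3.** *Let $W\not\equiv0$ and $K>0$. The following bounds hold with a constant depending only on $K$ and the data.*

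1. *If $Z\le KT$, then $\|q(\cdot,Z)\|_{L^2(T,\infty)}\le C$.*
2. *If $Z\le KT$ and $y\ge1$, then $|u_1(iy;T,Z)-1|\le Cy^{-1/2}$. In particular $s\le Cy^{-1/2}$.*
3. *If $T\le KZ$ and $0<y\le\frac12$, then $v=v(iy;T,Z)$ satisfies $\big\|2vv^\dagger/|v|^2-I-\rho(T,Z)\big\|\le Cy^{1/4}$.*
4. *If $q_0\in H^1$, $Z\le KT$ and $T\ge1$, then $\|q_t(\cdot,Z)\|_{L^2(T,\infty)}\le C$.*

*Proof.* The conservation law $\partial_z|q|^2=-D_t$ gives

$$\int_{t_1}^\infty|q(t,Z)|^2dt\le\|q_0\|_2^2+\int_0^Z(1+D(t_1,z))\,dz.$$

Average over $t_1\in(0,T)$ and use Theorem 1. This proves part 1.

By (15), $\int_0^\infty|u_2|^2dt\le1/(4y)$ for every $z$. Together with Theorem 1, this provides $t_1\in[T/2,T]$ such that

$$\int_0^Z(1+D+|u_2|^2)(t_1,z)\,dz\le C.$$

Since $|P|^2\le2(1+D)$, equation (14) gives $|\partial_zu_1|\le y^{-1}(1+D+|u_2|^2)$. Hence $u_1$ changes by $O(y^{-1})$ from $(t_1,0)$ to $(t_1,Z)$. From there to $(T,Z)$ it changes by at most $\int_{t_1}^T|qu_2|\,dt\le Cy^{-1/2}$. Now (16) and $s\le1-|u_1|^2$ prove part 2.

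The bound of Theorem 1 is symmetric in $t$ and $z$, and $\tilde D=D$. So part 2 applies to $g^{-1}v$, with spectral parameter $i/(2y)$. This proves part 3.

For part 4, the equation $\partial_zq_t=2qD$ shows that $q(\cdot,z)\in H^1$, and it gives

$$\partial_z(|q_t|^2-|q|^4)=2\partial_t(D|q|^2).$$

Take a cutoff $0\le\zeta(t)\le1$ that vanishes for $t\le T/2$, equals one for $t\ge T$, and has $|\zeta'|\le C/T$. Multiply by $\zeta^2$, integrate, and use part 1. At $z=Z$ we obtain

$$\|\zeta q_t\|_2^2\le C+C\|\zeta q\|_\infty^2\le C+C\|\zeta q_t\|_2 .$$

This proves part 4. ∎

## 4 Degenerate soliton groups

We prove Lemma 2 with a Blaschke–Potapov product [18]. Enumerate $\Lambda$ as $\mu_1,\mu_2,\dots$ and put $\eta_j=\operatorname{Im}\mu_j$. Starting from $\Theta_0=I$, define

$$\Theta_j=\Big(I-\frac{2i\eta_j}{\lambda-\bar\mu_j}\Pi_j\Big)\Theta_{j-1},$$

where $\Pi_j$ is the orthogonal projection onto the line $\Theta_{j-1}(\mu_j)\ell_{\mu_j}$. Each factor is a contraction in $\mathbb C_+$, is unitary on $\mathbb R$, and has determinant $b_{\mu_j}$.

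Since $S<\infty$, the product converges locally uniformly away from the points $\bar\mu_j$ and $\pm r$. Its limit $\Theta$ satisfies (7), $\|\Theta(0)-I\|\le2S/r$, and

$$\Theta(iy)=I-\frac2y\sum_j\eta_j\Pi_j+O\Big(\frac{rS+S^2}{y^2}\Big),\qquad q[\Theta]=-4\sum_j\eta_j(\Pi_j)_{12}. \tag{20}$$

The stated bounds follow. Each $\Pi_j$ is a continuous function of the first $j$ lines, and the convergence is uniform in the lines. This gives continuity. If all lines are coordinate axes, every $\Pi_j$ is diagonal.

Let $\hat\Theta$ be another solution of (7). The zeros of $B$ are simple, so $\ker\Theta(\mu)=\ell_\mu$, and this line contains the range of $\operatorname{adj}\Theta(\mu)$. Thus $E=\hat\Theta\operatorname{adj}(\Theta)/B$ belongs to $H^\infty$. Its boundary values lie in $SU(2)$, so $E^\dagger=\operatorname{adj}E$ is also the boundary value of an $H^\infty$ function. Hence $E$ is constant. ∎

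## 5 Limits of the Jost solutions

Let $t_n,z_n\to\infty$ with $r_n=\sqrt{z_n/(2t_n)}\to r\in(0,\infty)$. A subscript $n$ denotes evaluation at $(t_n,z_n)$. Then

$$\theta_n=t_n\Big(\lambda+\frac{r_n^2}\lambda\Big),\qquad |e^{-2i\theta_n}|=\exp\Big(2t_ny\Big(1-\frac{r_n^2}{|\lambda|^2}\Big)\Big). \tag{21}$$

For a label $a=(\mu,k)$, put

$$\tau_n=-2i\theta_n'(\mu),\qquad \gamma_{a,n}=(-1)^l\frac{l!}{k!}\,c_\mu\,\tau_n^{k-l}e^{-2i\theta_n(\mu)}.$$

Since $\mu$ is not real, $|\tau_n|\asymp t_n$. Therefore $|\gamma_{a,n}|\asymp e^{2\operatorname{Im}\mu\,(t_n-T_a(z_n))}$.

Pass to a subsequence on which every $\gamma_{a,n}$ has a limit $\gamma_a\in\mathbb C\cup\{\infty\}$, and on which $u_n\to u_\infty$ and $v_n\to v_\infty$ locally uniformly in $\mathbb C_+$. The boundary values then converge weak-$*$ in $L^\infty(\mathbb R)$, and $\det(u_\infty,v_\infty)=W$.

The set of labels with $\gamma_a\ne0,\infty$ is either empty or a single group $G$, which we call *active*. By Lemma 2, the matrix of the active DSG at $(t_n,z_n)$ converges to a limit $\Theta$. Let $B$ be its determinant. If no group is active, put $\Theta=I$ and $B=1$.

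**Proposition 1.** *We have $u_\infty=\delta\,\Theta e_1$ and $v_\infty=\dfrac{W}{\delta B}\,\Theta e_2$, where*

$$\delta(\lambda)=\prod_{\gamma_{(\mu,k)}=0}b_\mu(\lambda)\;\cdot\;\exp\left(\frac i\pi\int_{[-r,r]}\frac{\chi(x)\,d\nu(x)}{x-\lambda}\right). \tag{22}$$

*Here $\chi=1$ on $(-r,r)$ and $\chi(\pm r)\in[0,1]$. If $G$ is active, then $\delta B=\Delta_G$.*

The proof determines how each factor of $W$ is shared between $u_\infty$ and $v_\infty$.

### 5.1 The outer factor

For $w\in\mathbb C^2$ let $w^\perp=(\bar w_2,-\bar w_1)^\top$, so that $\det(w^\perp,w)=|w|^2$. Almost everywhere on $\mathbb R$, the vectors $u_n$ and $v_n$ have length one and $\Phi$ is unitary. Hence

$$u_n=Wv_n^\perp+(v_0^\dagger u_0)e^{-2i\theta_n}v_n,\qquad v_n=-Wu_n^\perp+(u_0^\dagger v_0)e^{2i\theta_n}u_n. \tag{23}$$

Take a closed interval in $(-r,r)\setminus\{0\}$. The integral of $e^{-2i\theta_n}v_n$ over it equals the integral over the upper semicircle with the same endpoints. That integral tends to zero by (21) and dominated convergence. So $e^{-2i\theta_n}v_n\to0$ weak-$*$ on $(-r,r)$. In the same way, $e^{2i\theta_n}u_n\to0$ weak-$*$ on $|x|>r$.

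Pass to the limit in (23) and use $\det(u_\infty,v_\infty)=W\ne0$ a.e. We obtain

$$\begin{aligned}u_\infty&=Wv_\infty^\perp,& |v_\infty|&=1&&\text{a.e. on }|x|<r,\\ v_\infty&=-Wu_\infty^\perp,& |u_\infty|&=1&&\text{a.e. on }|x|>r.\end{aligned} \tag{24}$$

### 5.2 The zeros

Fix a zero $\mu$ and choose $L$ with $Lv_0(\mu)\ne0$. Use the local coordinate

$$\zeta=\frac{\theta_n(\lambda)-\theta_n(\mu)}{\theta_n'(\mu)}.$$

Near $\mu$ these coordinates converge uniformly to a conformal coordinate with derivative one at $\mu$.

Let $\hat u_n$ and $\hat v_n$ be the functions $u_n$ and $c_\mu^{-1}(Lu_0/Lv_0)v_n$, expressed in $\zeta$. All their derivatives at $0$ converge as $n\to\infty$. By (17),

$$\hat u_n-c_\mu e^{-2i\theta_n(\mu)}e^{\tau_n\zeta}\hat v_n$$

vanishes to order $m_\mu$ at $0$. Apply the operator $\partial_\zeta^k(\partial_\zeta-\tau_n)^l$, which has order $m_\mu-1$. At $\zeta=0$ this gives

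$$\partial_\zeta^k(\partial_\zeta-\tau_n)^l\hat u_n=c_\mu e^{-2i\theta_n(\mu)}(\partial_\zeta+\tau_n)^k\partial_\zeta^l\hat v_n.$$

After division by $k!\,(-\tau_n)^l$,

$$\frac{\hat u_n^{(k)}(0)}{k!}+O(t_n^{-1})=\gamma_{a,n}\left(\frac{\hat v_n^{(l)}(0)}{l!}+O(t_n^{-1})\right). \tag{25}$$

Increasing $k$ by one multiplies $|\gamma_{a,n}|$ by a factor of order $t_n^2$. So $\gamma_a=0$ for the first $k_0$ values of $k$ and $\gamma_a=\infty$ for the last $l_0$ values, with at most one value in between.

By (25), $u_\infty$ vanishes at $\mu$ to order at least $k_0$, and $v_\infty$ to order at least $l_0$. If there is a value in between, its label $a$ is active and has $(k,l)=(k_0,l_0)$. In that case (25) also gives

$$\lim_{\lambda\to\mu}\frac{u_\infty(\lambda)}{(\lambda-\mu)^k}=\gamma_a\lim_{\lambda\to\mu}\frac{v_\infty(\lambda)}{(\lambda-\mu)^l}. \tag{26}$$

### 5.3 The singular factor away from $\pm r$

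Let $0<r'<r''<r$, and let $\Sigma$ be the singular inner function of the restriction of $\nu_s$ to $[-r',r']$. Then $|\Sigma|\ge c>0$ for $|\lambda|\ge r''$.

On the half disk $|\lambda|<r''$, the function $h_n$ of (17) satisfies $|h_n|\le2$ for large $n$, by (21). For each $n$, the quotient $h_n/\Sigma$ is bounded there, by (17). Its boundary values are at most $2/c$ almost everywhere. The maximum principle gives $|h_n|\le(2/c)|\Sigma|$ in the half disk, uniformly in $n$.

In the half disk $h_n\to(Lv_0)u_\infty$. So $\Sigma$ divides $(Lv_0)u_\infty$ for every $L$. Since $v_0$ has no inner divisor, $\Sigma$ divides $u_\infty$. Letting $r'\uparrow r$, we conclude that the singular factor of $W$ carried by $(-r,r)$ divides $u_\infty$.

For $r<r''<r'$, apply the same argument to $e^{2i\theta_n}h_n$ on $|\lambda|>r''$, using $|e^{2i\theta}h|\le|W|e^{zy/|\lambda|^2}$. It shows that $e^{i\alpha_\infty\lambda}$ and the singular factor carried by $|x|>r$ divide $v_\infty$.

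### 5.4 Point masses at $\pm r$

Fix $x_0\in\mathbb R$. For $F\in H^\infty$, let $\alpha(F)$ be the largest $\alpha$ such that

$$|F|\le C\exp\big(-\alpha y/|\lambda-x_0|^2\big)$$

for some $C$, with $\alpha(0)=\infty$. Thus $\pi\alpha(F)$ is the mass at $x_0$ of the singular measure of $F$. We have $\alpha(F_1F_2)=\alpha(F_1)+\alpha(F_2)$. We also have $\alpha(F_1+F_2)\ge\min_j\alpha(F_j)$, with equality if the two values differ. For a vector, $\alpha$ is the minimum over the components.

**Lemma 4.** *Let $F_n\in H^\infty$ satisfy $|F_n|\le2$ and $F_n\to F$ pointwise, and let $\alpha\ge0$. Suppose that $\varepsilon_n\to0^+$ and*

$$\limsup_n\,\varepsilon_n\ln|F_n(x_0+\varepsilon_ne^{i\phi})|\le-\alpha\sin\phi\qquad(0<\phi<\pi).$$

*Then $\alpha(F)\ge\alpha$.*

*Proof.* The function $\psi_n=\ln|F_n/2|+\alpha y/|\lambda-x_0|^2$ is subharmonic and bounded above on $\{\lambda\in\mathbb C_+:|\lambda-x_0|>\varepsilon_n\}$. Its upper limits on the real part of the boundary are nonpositive.

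The map $\lambda\mapsto\lambda+\varepsilon_n^2/(\lambda-x_0)$ sends this domain onto $\mathbb C_+$. It shows that harmonic measure on the semicircle, seen from a fixed $\lambda$, is at most $C\varepsilon_n\,d\phi$. Hence

$$\psi_n(\lambda)\le C\int_0^\pi\Big(\varepsilon_n\ln\big|\tfrac12F_n(x_0+\varepsilon_ne^{i\phi})\big|+\alpha\sin\phi\Big)^+d\phi .$$

The right side tends to zero by dominated convergence. ∎

Now let $x_0=\pm r$, and write $\alpha=\alpha(W)$, $\alpha_u=\alpha(u_\infty)$ and $\alpha_v=\alpha(v_\infty)$. We claim that

$$\alpha_u+\alpha_v=\alpha,\qquad\text{and}\qquad \alpha_u=\alpha_v=\tfrac12\alpha\ \text{ if a group is active}. \tag{27}$$

The inequality $\alpha_u+\alpha_v\le\alpha$ follows from $\det(u_\infty,v_\infty)=W$.

For a vector function $w\not\equiv0$, the functionals $L$ with $\alpha(Lw)>\alpha(w)$ form a proper subspace. We can therefore choose $L$ and $L'$ of norm one such that

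$$X_n=(Lv_0)(L'u_n),\qquad Y_n=(Lu_0)(L'v_n)$$

have limits $X,Y$ with $\alpha(X)=\alpha_u$ and $\alpha(Y)=\alpha_v$.

Put $d_n=X_n-e^{-2i\theta_n}Y_n$ and $\varepsilon_n=t_n^{-2/3}$. By (17), $\ln|d_n|\le2t_ny-\alpha y/|\lambda-x_0|^2$. Since $t_n\varepsilon_n^2\to0$,

$$\limsup_n\,\varepsilon_n\ln|d_n(\lambda_n)|\le-\alpha\sin\phi\quad\text{whenever }\lambda_n=x_0+\varepsilon_n(e^{i\phi}+o(1)). \tag{28}$$

**Dilation.** Let $\lambda'=e^{1/t_n}\lambda$ and $J_n(\lambda)=e^{2i(\theta_n(\lambda')-\theta_n(\lambda))}$. The difference $\theta_n(\lambda')-\theta_n(\lambda)$ is a positive combination of $\lambda$ and $-1/\lambda$, so $|J_n|\le1$ in $\mathbb C_+$. Also $J_n\to J=e^{2i(\lambda-r^2/\lambda)}$. We have the identity

$$J_nX_n(\lambda')Y_n(\lambda)-X_n(\lambda)Y_n(\lambda')=J_nd_n(\lambda')Y_n(\lambda)-d_n(\lambda)Y_n(\lambda').$$

The left side is bounded by $2$ and tends to $(J-1)XY$. Near $x_0$ we have $\lambda'-\lambda=o(\varepsilon_n)$, so (28) applies to both terms on the right. Lemma 4 gives $\alpha((J-1)XY)\ge\alpha$. The function $J-1$ is analytic at $x_0$ and not identically zero, so $\alpha(J-1)=0$. This proves the first part of (27).

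**Reflection.** If a group is active, then (9) gives $r_n-r=O(t_n^{-1}\ln t_n)=o(\varepsilon_n)$. Define $F^\sharp(\lambda)=\overline{F(r_n^2/\bar\lambda)}$. Since $\theta_n^\sharp=\theta_n$,

$$X_nX_n^\sharp-Y_nY_n^\sharp=X_nd_n^\sharp+e^{2i\theta_n}d_nY_n^\sharp .$$

At $\lambda=x_0+\varepsilon_ne^{i\phi}$ we have

$$r_n^2/\bar\lambda=x_0+\varepsilon_n(e^{i(\pi-\phi)}+o(1)),\qquad \varepsilon_n\ln|e^{2i\theta_n}|\to0.$$

So (28) and Lemma 4 give $\alpha(XX^\sharp-YY^\sharp)\ge\alpha$, where $\sharp$ now refers to the radius $r$.

The function $y/|\lambda-x_0|^2$ is invariant under $\lambda\mapsto r^2/\bar\lambda$. Hence $\alpha(XX^\sharp)=2\alpha_u$ and $\alpha(YY^\sharp)=2\alpha_v$. If $\alpha_u\ne\alpha_v$, then $\alpha(XX^\sharp-YY^\sharp)=2\min(\alpha_u,\alpha_v)<\alpha$, a contradiction. This proves (27).

### 5.5 Proof of Proposition 1

Define $\delta$ by (22), with $\chi(x_0)=\alpha_u/\alpha$ at $x_0=\pm r$. If $\alpha=0$, take $\chi(x_0)=\frac12$. When $G$ is active, the labels with $\gamma_a=0$ are exactly those trailing $G$, so (27) gives $\delta B=\Delta_G$.

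By Sections 5.2–5.4, the inner part of $\delta$ divides $u_\infty$, and the inner part of $W/(\delta B)$ divides $v_\infty$. On $\mathbb R$, the modulus $|\delta|$ equals $|W|$ for $|x|<r$ and $1$ for $|x|>r$. By (24) and Smirnov's principle, the matrix

$$\hat\Theta=\Big(\frac{u_\infty}{\delta},\ \frac{\delta B}{W}\,v_\infty\Big)$$

belongs to $H^\infty$ and is unitary a.e. on $\mathbb R$. Its determinant is $B$.

For an active label, (26) becomes $\hat\Theta(\mu)e_1=w_aB'(\mu)\hat\Theta(\mu)e_2$, where

$$w_a=\gamma_a\lim_{\lambda\to\mu}\frac{(\lambda-\mu)^{k-l+1}W}{\Delta_G^2}.$$

Since $t_n\sim z_n/(2|\mu|^2)$, we have $\tau_n\sim2z_n\operatorname{Im}\mu/(|\mu|^2\mu)$. Hence $w_a=\lim_n\omega_a(z_n)e^{-2i\theta_n(\mu)}$.

So $\hat\Theta$ and $\Theta$ solve (7) with the same lines, and $\hat\Theta=E\Theta$ with $E\in SU(2)$. By Lemma 3(2), $u_\infty(iy)\to e_1$ as $y\to\infty$. Also $\delta(iy)\to1$. Therefore $Ee_1=e_1$, which means $E=I$. ∎

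## 6 Soliton asymptotics

The bounds of Lemma 2 give the convergence of the series in parts 1 and 2 of Theorem 2. Consider a subsequence as in Section 5 that lies in the region concerned. Every inactive group tends to the background by (12). By dominated convergence,

$$\sum_Gq_G(t_n,z_n)\to q[\Theta],\qquad -\sigma_3+\sum_G\big(\rho_G(t_n,z_n)+\sigma_3\big)\to\rho[\Theta], \tag{29}$$

with the ranges of summation used in the theorem.

### 6.1 The medium

Let $W(iy)\ne0$. By Proposition 1, the direction of $v_n(iy)$ tends to that of $\Theta(iy)e_2$. Apply Lemma 3(3), and let first $n\to\infty$ and then $y\to0$. Since $\Theta(0)$ is unitary,

$$\rho(t_n,z_n)\to\Theta(0)(2e_2e_2^\dagger-I)\Theta(0)^\dagger=\rho[\Theta].$$

Every sequence in the region with $z_n\to\infty$ has a subsequence of this kind. So (29) proves part 2 of Theorem 2.

### 6.2 A local conservation law

We next show that the field is close to $yp$ when $y$ is large. With the notation of Section 3.2, define

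$$A(t,z)=-\int_t^\infty|q_0|^2-\int_0^z(1+D(t,z'))\,dz',\qquad H=A-f+2ys.$$

Then $A_t=|q|^2$ and $A_z=-(1+D)$. From (14),

$$s_t=4ys(1-s)-\operatorname{Re}(\bar qp),\qquad 2ys_z=-\operatorname{Re}(\bar Pp)-2(1-D)s+2s\kappa.$$

Also $|p|^2=4s(1-s)$ and $\kappa=1+D(1-2s)+\operatorname{Re}(\bar Pp)$. Combining these identities with (18) gives

$$H_t=|q-yp|^2-4y^2s^2,\qquad H_z=2s(\kappa-1). \tag{30}$$

By Lemma 1, $H(t,0)\to0$ as $t\to\infty$.

**Lemma 5.** *Fix $r>0$ and put $T=Z/(2r^2)$. For all large $y$,*

$$\limsup_{Z\to\infty}\|(q-yp)(\cdot,Z)\|_{L^2(T,\infty)}\le Cy^{-1/4},$$

*with $C$ independent of $y$.*

*Proof.* In Proposition 1 the matrix $\Theta$ is a contraction, so $|u_\infty|\ge|\delta B|$. For $y\ge2\operatorname{Im}\mu$,

$$-2y\ln|b_\mu(iy)|=y\ln\Big(1+\frac{4y\operatorname{Im}\mu}{|iy-\mu|^2}\Big)\le16\operatorname{Im}\mu, \tag{31}$$

and the left side tends to $4\operatorname{Im}\mu$ as $y\to\infty$. It follows from (22) that $\limsup_Z\big(-f(T/2,Z)\big)\le C$, uniformly for large $y$.

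The function $f$ is nonpositive and nonincreasing in $z$. So for large $Z$ and all $z\le Z$, (18) gives

$$\int_{T/2}^\infty4y^2s(t,z)\,dt\le C. \tag{32}$$

Integrate (32) over $z\in(0,Z)$. We find a point $t_*\in[T/2,T]$ with $\int_0^Zs(t_*,z)\,dz\le Cy^{-2}$. We also find a sequence $t'_j\to\infty$ with $\int_0^Zs(t'_j,z)\,dz\to0$. Since $|H_z|\le2s$,

$$|H(t_*,Z)|\le|H(t_*,0)|+Cy^{-2},\qquad \lim_jH(t'_j,Z)=0. \tag{33}$$

By (32) and Lemma 3(2), $\int_{T/2}^\infty4y^2s^2\,dt\le Cy^{-1/2}$. Now integrate the first equation of (30) from $t_*$ to $t'_j$. Letting $j\to\infty$ and then $Z\to\infty$ proves the lemma. ∎

### 6.3 Proof of Theorem 3

Let $r$ be a continuity point of $\mathcal E$, and let $T=Z/(2r^2)$. No zero has modulus $r$, and $\nu(\{\pm r\})=0$. Proposition 1 gives

$$-f(T,Z)\to\varphi_r(y):=-2y\sum_{|\mu|<r}m_\mu\ln|b_\mu(iy)|+\frac2\pi\int_{|x|<r}\frac{y^2\,d\nu(x)}{x^2+y^2}.$$

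Put $\alpha_0=\nu(\{0\})/\pi$. By (31), $\varphi_r(y)\to\mathcal E(r)+2\alpha_0$ as $y\to\infty$. For fixed $y$, $\varphi_r(y)\to2\alpha_0$ as $r\to0$. Since $f$ is nondecreasing in $t$, the latter limit gives $\liminf_Zf(\infty,Z)\ge-2\alpha_0$.

For the reverse inequality, let $z\ge\alpha_0$. Then (17) gives

$$|(Lv_0)u|\le2\exp\big(2ty-\alpha_0y/|\lambda|^2\big)$$

for every $L$. Hence $e^{-i\alpha_0/\lambda}$ divides $u$, and

$$f(t,z)\le-2\alpha_0\qquad(z\ge\alpha_0). \tag{34}$$

Thus $f(\infty,Z)\to-2\alpha_0$. By (18) and Lemma 3(2),

$$\int_T^\infty|yp|^2dt=\int_T^\infty4y^2s(1-s)\,dt=\big(f(\infty,Z)-f(T,Z)\big)\big(1+O(y^{-1/2})\big).$$

Let $Z\to\infty$ and then $y\to\infty$. Lemma 5 yields the theorem. ∎

### 6.4 The field

Write $q^{\rm sol}=\sum_{r_G\le R}q_G$, and fix a small continuity point $r'$ of $\mathcal E$.

Along a subsequence as in Section 5 with $r\le R$, Proposition 1 and (20) give, for large $y$,

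$$yp_n\to\frac{2y\,\Theta_{11}(iy)\overline{\Theta_{21}(iy)}}{|\Theta(iy)e_1|^2}=q[\Theta]+O(y^{-1}).$$

The constant depends only on $R$ and $W$. With (29), this shows that

$$\limsup_{z\to\infty}\ \sup_{z/(2R^2)\le t\le z/(2r'^2)}|yp-q^{\rm sol}|\le Cy^{-1}.$$

Combine this with Lemma 5 and let $y\to\infty$. We find that $q-q^{\rm sol}\to0$ in $L^2+L^\infty$ on this interval.

On $t\ge z/(2r'^2)$, the squared $L^2$ norm of $q$ tends to $\mathcal E(r')$. The groups with $r'<r_G\le R$ contribute $o(1)$ uniformly there, by (12). Those with $r_G\le r'$ contribute at most $\mathcal E(r')/2$. Since $\mathcal E(r')\to0$ as $r'\to0$, the first claim of Theorem 2(1) follows.

The functions $q^{\rm sol}(\cdot,z)$ are uniformly equicontinuous. Indeed, by (20) they are uniformly convergent series of continuous functions of finitely many lines (8), and each line moves with bounded speed in $t$. If $q_0\in H^1$, Lemma 3(4) gives the same equicontinuity for $q$. Convergence in $L^2+L^\infty$ then implies uniform convergence. This completes part 1.

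### 6.5 The stable medium

Let $\rho_0=-\sigma_3$, so that $A(0,Z)=-\|q_0\|_2^2$. Since $A\le H+f$, equations (33) and (34) give

$$\|q(\cdot,Z)\|_2^2\le\|q_0\|_2^2-2\alpha_0\qquad\text{for large }Z.$$

By Theorem 3, $\mathcal E(\infty)$ is finite. So the sum over all groups converges uniformly.

On $z=0$, (14) and (16) show that $2yu_2=\bar q_0u_1+\partial_tu_2\to\bar q_0$ in distributions as $y\to\infty$. Also $W(iy)\to1$, so $\alpha_\infty=0$. Weak lower semicontinuity, together with (15), (6) and (31), gives

$$\|q_0\|_2^2\le\liminf_{y\to\infty}\,y\big(1-|u_0(iy)|^2\big)\le\lim_{y\to\infty}2y\ln\frac1{|W(iy)|}=\mathcal E(\infty)+2\alpha_0.$$

Hence, at continuity points $R$ of $\mathcal E$,

$$\limsup_{z\to\infty}\int_0^{z/(2R^2)}|q|^2\,dt\le\mathcal E(\infty)-\mathcal E(R).$$

On this interval the groups with $r_G<R$ contribute $o(1)$ uniformly. Those with $r_G\ge R$ contribute at most $\frac12(\mathcal E(\infty)-\mathcal E(R))$ everywhere. Combine these bounds with part 1 and let $R\to\infty$. This proves part 3 and completes the proof of Theorem 2. ∎

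## 7 High-order solitons

Let $M$ solve Riemann–Hilbert Problem 1 or 4 of [1], with $D_-=-1$. We use the following facts from that paper.

- $M$ is rational, $M(\infty)=I$, and $M$ takes values in $SU(2)$ on $\mathbb R$.
- $Me^{i\theta\sigma_3}$ solves (2), with $q=-2i\lim_{\lambda\to\infty}\lambda M_{12}$ and $\rho=-M(0)\sigma_3M(0)^{-1}$.
- At each pole $\mu\in\mathbb C_+$, both $Me_2$ and $Me_1-p_\mu(\lambda)(\lambda-\mu)^{-m_\mu}e^{-2i\theta}Me_2$ are analytic. Here $p_\mu$ is the norming polynomial, and $p_\mu(\mu)\ne0$.

Put $B_*=\prod_\mu b_\mu^{m_\mu}$, $\hat u=B_*Me_1$ and $\hat v=Me_2$. These vectors solve the equations for $u$ and $v$. They satisfy $|B_*|\le|\hat u|,|\hat v|\le1$ in $\mathbb C_+$.

At $\lambda=iy$ we have $\partial_t|\hat u|^2=4y|\hat u_2|^2$ and $\partial_z|\hat v|^2=2y|\hat v_z|^2$. Therefore

$$\int_0^\infty|2y\hat u_2|^2dt\le y\big(1-|B_*(iy)|^2\big),\qquad \int_0^\infty|\hat v_z|^2dz\le\frac{1-|B_*(iy)|^2}{2y}.$$

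Let $y\to\infty$ in the first bound and $y\to0$ in the second. Fatou's lemma gives (3).

The two analytic vectors at $\mu$ have determinant one, so $\hat v(\mu)\ne0$. Also $\hat u(\mu)=c_\mu e^{-2i\theta(\mu)}\hat v(\mu)$ with

$$c_\mu=p_\mu(\mu)\lim_{\lambda\to\mu}\frac{B_*(\lambda)}{(\lambda-\mu)^{m_\mu}}\ne0.$$

Thus the rational vectors $\hat u$ and $\hat v$ have no zeros in $\mathbb C_+$, and hence no inner divisors. As bounded solutions they are proportional to $u$ and $v$. They have length one on $\mathbb R$, so the factors of proportionality are unimodular constants. The first constant is $1$ by the behaviour at $i\infty$, and the second can be absorbed in $g_0(0)$. Hence $W=B_*$ and $\nu=0$.

For simple poles, (11) becomes

$$\omega_a=p_\mu(\mu)\prod_{|\mu'|>|\mu|}b_{\mu'}(\mu)^2,$$

which is the constant $\omega^{(+)}_{j,k}$ of [1].

For a single pole $\lambda_\circ$ of order $N$, each label $(\lambda_\circ,k)$ forms its own group. Here $\Delta_G=b_{\lambda_\circ}^{k+1}$ and $c_{\lambda_\circ}=\omega_{\circ,0}(2i\eta)^{-N}$. So (11) gives

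$$\omega_{(\lambda_\circ,k)}(z)=\frac{l!}{k!}\,\frac{\omega_{\circ,0}}{(2\eta)^{2l}}\left(\frac{2\eta z}{r^2\lambda_\circ}\right)^{k-l},\qquad l=N-1-k.$$

By (8) and (20), a single soliton with norming constant $\omega$ has modulus

$$2\eta\operatorname{sech}\Big(2\eta\Big(t-\frac z{2r^2}\Big)+\ln\frac{|\omega|}{2\eta}\Big).$$

Setting the argument equal to zero gives the positions in Corollary 1. The first two terms in the bracket there change sign under $k\mapsto N-1-k$, so they cancel in the mean. ∎

## References

1. S. Li, On zero-background solitons of the sharp-line Maxwell–Bloch equations, arXiv:2402.02166.
2. M. J. Ablowitz, D. J. Kaup, A. C. Newell, Coherent pulse propagation, a dispersive, irreversible phenomenon, J. Math. Phys. 15 (1974).
3. I. R. Gabitov, V. E. Zakharov, A. V. Mikhailov, Maxwell–Bloch equation and the inverse scattering method, Theor. Math. Phys. 63 (1985).
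4. S. Li, P. D. Miller, On the Maxwell–Bloch system in the sharp-line limit without solitons, arXiv:2105.13293.
5. V. Kotlyarov, O. Minakov, Maxwell–Bloch equations without spectral broadening: the long-time asymptotics of an input pulse in a long two-level laser amplifier, Nonlinearity 36 (2023) 5007; arXiv:2210.01175.
6. M. S. Filipkovska, V. P. Kotlyarov, E. A. Melamedova, Maxwell–Bloch equations without spectral broadening: gauge equivalence, transformation operators and matrix Riemann–Hilbert problems, J. Math. Phys. Anal. Geom. 13 (2017).
7. S. Li, G. Biondini, C. Schiebold, On the degenerate soliton solutions of the focusing nonlinear Schrödinger equation, J. Math. Phys. 58 (2017) 033507.
8. E. Olmedilla, Multiple pole solutions of the nonlinear Schrödinger equation, Physica D 25 (1987) 330–346.
9. C. Schiebold, Asymptotics for the multiple pole solutions of the nonlinear Schrödinger equation, Nonlinearity 30 (2017).
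10. X. Zhang, L. Ling, Asymptotic analysis of high order soliton for the Hirota equation, arXiv:2008.12631.
11. X. Zhou, Direct and inverse scattering transforms with arbitrary spectral singularities, Comm. Pure Appl. Math. 42 (1989).
12. T. Tao, C. Thiele, Nonlinear Fourier analysis, arXiv:1201.5129.
13. M. Alexis, G. Mnatsakanyan, C. Thiele, Quantum signal processing and nonlinear Fourier analysis, arXiv:2310.12683.
14. C. Remling, The absolutely continuous spectrum of Jacobi matrices, Ann. of Math. 174 (2011).
15. K. Pohlmeyer, Integrable Hamiltonian systems and interactions through quadratic constraints, Comm. Math. Phys. 46 (1976).
16. B. Harrop-Griffiths, R. Killip, M. Vişan, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$, Forum Math. Pi 12 (2024).
17. J. B. Garnett, *Bounded Analytic Functions*, Academic Press, 1981.
18. V. P. Potapov, The multiplicative structure of $J$-contractive matrix functions, Trudy Moskov. Mat. Obshch. 4 (1955).
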